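\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\Fs}{\mathcal{F}^s}
\newcommand{\Fc}{\mathcal{F}^c}
\newcommand{\Fu}{\mathcal{F}^u}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\id}{\operatorname{id}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{\textbf{Remark}}

\title[Derived-from-Anosov systems with center of any dimension]
{Ergodicity and rigidity of derived-from-Anosov systems
with center of any dimension}
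\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider diffeomorphisms of the $n$-torus joined to an irreducible Anosov
automorphism by a path of partially hyperbolic diffeomorphisms. The center may
have any dimension. Under a bunching condition, every such diffeomorphism is
essentially accessible, and hence ergodic if it preserves volume. If its stable
and unstable bundles are jointly integrable, then it is Anosov. No closeness to
the linear map is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A diffeomorphism $f$ of a closed manifold is \emph{partially hyperbolic} if the
tangent bundle has a dominated splitting $E^s\oplus E^c\oplus E^u$ in which
$E^s$ is uniformly contracted and $E^u$ is uniformly expanded. These two bundles
are tangent to foliations $\Fs$ and $\Fu$. A set is \emph{$us$-saturated} if it
contains the stable and unstable leaves of each of its points, and the minimal
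non-empty such sets are the \emph{accessibility classes}. We call $f$
\emph{accessible} if there is only one class, and \emph{essentially accessible}
if every measurable $us$-saturated set has zero or full volume.

A partially hyperbolic diffeomorphism of a torus is \emph{derived-from-Anosov}
if it is homotopic to an Anosov automorphism. The examples of Ma\~n\'e
\cite{Mane} and of Bonatti and Viana \cite{BV} are basic models of robust
dynamics without hyperbolicity. On $\bbT^3$, two facts hold throughout this
class. Every conservative $C^2$ system is ergodic \cite{HU,GanShi}, and every
$C^{1+\al}$ system is either accessible or Anosov \cite{HS}. The first fact is a
case of the ergodicity conjecture of Rodriguez Hertz, Rodriguez Hertz and Ures,
settled in dimension three by Fenley and Potrie \cite{FP}.

The proofs on $\bbT^3$ depend on the ordering of points along a center leaf, and
much less is known when the center has higher dimension. Rodriguez Hertz
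\cite{RH} and Argentieri and Ulliana \cite{AU} prove ergodicity for
$C^{22}$-small conservative perturbations of ergodic automorphisms with
two-dimensional center. Gogolev and Shi \cite{GoShi} obtain spectral rigidity
from joint integrability for diffeomorphisms assumed to be Anosov. This leaves
the following global problem.

\begin{question}\label{ques}
Let $f$ be a derived-from-Anosov diffeomorphism of $\bbT^n$ with irreducible
linear part and center of any dimension. If $f$ is conservative, is it ergodic?
If $E^s\oplus E^u$ is integrable, is $f$ Anosov?
\end{question}

We answer both parts positively on the whole connected component of the linear
map, under a bunching condition.

Let $A\in GL(n,\bbZ)$ have a partially hyperbolic splitting
$\bbR^n=V^s\oplus V^c\oplus V^u$ with non-zero summands. We do not require $A$
to be hyperbolic, nor $V^c$ to be neutral. Let $f$ be partially hyperbolic and
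homotopic to $A$, with $\dim E^\sigma=\dim V^\sigma$ for $\sigma=s,c,u$, and let
$F$ be a lift of $f$ to $\bbR^n$. As in Franks \cite{Franks}, there is a unique
continuous map $h:\bbR^n\to V^s\oplus V^u$, at bounded distance from the linear
projection, such that $h\circ F=A\circ h$. We use three conditions.

\begin{itemize}
\item $A$ has \emph{no central factor} if each irreducible factor over $\bbQ$
of its characteristic polynomial has a root which is not an eigenvalue of
$A|_{V^c}$. This is automatic if the polynomial is irreducible.

\item $f$ is \emph{center-fibered} if it is dynamically coherent, the lifted
center leaves are exactly the fibers of $h$, and $h$ is injective on every
lifted stable or unstable leaf.

\item $f$ has \emph{$\ep$-weak center} if there are $C,\chi>0$ such that, for
all $k\ge0$,
\[
\|Df^k|_{E^s}\|,\ \|Df^{-k}|_{E^u}\|\le Ce^{-\chi k},
\qquad \|Df^{\pm k}|_{E^c}\|\le Ce^{\ep\chi k},
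\]
and the same bounds hold for $A$ on $V^s$, $V^u$ and $V^c$.
\end{itemize}

Fisher, Potrie and Sambarino \cite{FPS} proved that if $A$ is hyperbolic and $f$
is joined to $A$ by a path of partially hyperbolic diffeomorphisms, then $f$ has
all the properties in the second item. These properties also hold whenever $f$
is leaf conjugate to $A$ (Lemma \ref{lem:leafconj}).

\begin{thm}\label{thm:main}
For every $n$ and $\al\in(0,1]$ there is $\ep>0$ with the following property.
Let $f$ be a $C^{1+\al}$ center-fibered diffeomorphism of $\bbT^n$ with
$\ep$-weak center, whose linear part $A$ has no central factor.
\begin{enumerate}
\item The diffeomorphism $f$ is essentially accessible.
\item If $E^s\oplus E^u$ is tangent to a foliation, then $f$ is topologically
conjugate to $A$, and the conjugacy is a $C^{1+\al/4}$ diffeomorphism along each
center leaf. If also $A$ is hyperbolic, then $f$ is Anosov.
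\end{enumerate}
\end{thm}

The theorem does not assume that $f$ preserves volume. In the conservative case,
the work of Burns and Wilkinson \cite{BW} gives the following.

\begin{cor}\label{cor:ergodic}
If $f$ is as in Theorem \ref{thm:main}, is $C^2$ and preserves volume, then it
is ergodic and has the Kolmogorov property. In particular, this holds for every
conservative $C^2$ diffeomorphism with $\ep$-weak center which is joined to an
irreducible Anosov automorphism by a path of partially hyperbolic
diffeomorphisms.
\end{cor}

It was shown in \cite{HS} that a deformation of an Anosov map of $\bbT^3$ cannot
open up the $us$-foliation into a proper lamination. The next theorem extends
this to every center dimension, and it needs only $C^1$ regularity.

\begin{thm}\label{thm:dense}
For every $n$ there is $\ep>0$ such that, if $f$ is a $C^1$ center-fibered
diffeomorphism of $\bbT^n$ with $\ep$-weak center and $A$ has no central factor,
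then every accessibility class is dense. If moreover every point is
non-wandering, then $f$ is transitive.
\end{thm}

We also obtain the dichotomy of \cite{HS} in the following cases.

\begin{cor}\label{cor:dichotomy}
Let $f$ be as in Theorem \ref{thm:main}. Suppose that $\dim E^c=1$, or that
$\dim E^c=2$ and $f$ has a periodic point with non-real center eigenvalues. Then
$f$ is accessible or conjugate to $A$. If $A$ is hyperbolic and $f$ is not
Anosov, then $f$ is accessible.
\end{cor}

The hypotheses allow center dynamics far from that of $A$. Let $Q$ be a monic
integer polynomial of degree $d$ with $Q(0)\ne0$ and no root of modulus one. Let
$A_N$ be the companion matrix of $X^{d+2}+NXQ(X)+1$. As $N\to\infty$, one
eigenvalue is of order $N$, one is of order $1/N$, and the other $d$ converge to
the roots of $Q$. There is no central factor for large $N$: only finitely many
polynomials could be one, and each divides at most one member of the family.
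Now let $g$ be a diffeomorphism which slides points along the linear center
leaves. Then $A_N\circ g$ satisfies the hypotheses as long as its center
derivative and the inverse of that derivative have norm at most $N^{\ep/2}$.
This leaves room to change the indices of periodic points and to destroy all
domination inside $E^c$.

\begin{remark}
The hypotheses also hold on a $C^1$-neighborhood of any non-hyperbolic ergodic
automorphism, with $V^c$ its neutral subspace. There is no central factor by
Kronecker's theorem, and nearby maps are dynamically coherent and leaf conjugate
to $A$ by \cite[\S7]{HPS}. So the local case of Corollary \ref{cor:ergodic}
contains the stable ergodicity theorems of \cite{RH,AU}, in the $C^1$ topology
and for any center dimension.
\end{remark}

If $A$ has a central factor, then $A$ itself is not essentially accessible, so
the algebraic condition is necessary. Some bunching is necessary in Theorem
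\ref{thm:dense} as well. Indeed, take the product of a strong Anosov map of
$\bbT^2$ with Smale's derived-from-Anosov map of $\bbT^2$, and let the center be
the linear stable direction of the second factor. The product of $\bbT^2$ with
the attractor is a proper closed $us$-saturated set.

We do not know whether bunching can be dropped for irreducible $A$, so Question
\ref{ques} is not settled in full. Our $\ep$ is very small, and the results on
$\bbT^3$ quoted above are not special cases of ours. We also do not classify the
accessibility classes which are neither open nor leaves of a $us$-foliation.

\smallskip

The proof has two main steps. First, $us$-paths with boundedly many legs of size
$L$ reach an $L^{-1/\kappa}$-dense set, where $\kappa$ depends only on $n$. We
prove this by building a cycle of top dimension inside the saturation of a small
ball, one dimension at a time. Second, a measurable function is constant if its
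symmetries have polynomially dense orbits and small distortion.

The use of holonomies indexed by lattice vectors, with bounds of the form
$L^{O(\ep)}$, comes from \cite{RH}. The first stage of our induction is a
version of the volume argument of \cite{RH,AU}, and the exact sequence used at
each stage is a variant of Milnor's sequence for infinite cyclic covers
\cite{Milnor}. The second step is inspired by the extraction of vector fields
from maps close to the identity, as in Nakai \cite{Nakai}. Regularity of
holonomies between center leaves is known \cite{PSW,Brown}, but we prove the
version we need in order to control the exponents.

\vskip2mm
\noindent{\bf Organization of the paper:} Section \ref{sec:univ} contains the
estimates for holonomies. Section \ref{sec:dense} proves Theorem
\ref{thm:dense} in a quantitative form. Section \ref{sec:meas} proves essential
accessibility and ergodicity, and Section \ref{sec:rigid} proves the rigidity
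statements.

\section{Holonomies on the universal cover}\label{sec:univ}

Write $\pi^\sigma$ for the projection onto $V^\sigma$, and put
$v^\sigma=\pi^\sigma v$. We begin with a fact about the lattice.

\begin{lemma}\label{lem:lattice}
If $A$ has no central factor, there is $C$ such that for every $R\ge1$ the
vectors $t\in\bbZ^n$ with $|t^c|\le1/R$ and $|t|\le CR^n$ span $\bbR^n$.
\end{lemma}

\begin{proof}
The semisimple part $S$ of $A$ is a rational matrix, and each $\pi^\sigma$ is a
real polynomial in $S$. Split $\bbQ^n$ into irreducible $S$-invariant subspaces.
Let $W$ be the real span of one of them, and let $k=\dim W$. Since $A$ has no
central factor, $\pi^cW=W\cap V^c$ has dimension less than $k$.

There are at least $T^k/C$ points of $W\cap\bbZ^n$ of norm at most $T$, and
their center components lie in a ball of radius $CT$ in $\pi^cW$. For large $T$,
the pigeonhole principle gives a non-zero $t\in W\cap\bbZ^n$ with $|t|\le2T$ and
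$|t^c|\le CT^{-1/n}$. Let $q$ be a common denominator for $S$. The integer
vectors $(qS)^it$, $0\le i<k$, span $W$ and satisfy the same bounds with larger
constants. Take $T$ to be a large multiple of $R^n$.
\end{proof}

We now turn to the dynamics. All foliations are lifted to $\bbR^n$, and
$d_s,d_c,d_u$ denote distances along leaves. The components of $h$ are
\[
h^u=\lim_{k\to\infty}A^{-k}\pi^uF^k,\qquad
h^s=\lim_{k\to\infty}A^{k}\pi^sF^{-k}.
\]
Thus $h^u$ is constant on stable leaves, $h^s$ is constant on unstable leaves,
and $h(x+m)=h(x)+m^s+m^u$ for $m\in\bbZ^n$.

A dynamically coherent $f$ is \emph{leaf conjugate} to $A$ if a homeomorphism
$\zeta$ homotopic to the identity takes the center leaves of $f$ to those of
$A$, and $\zeta f(\mathcal L)=A\zeta(\mathcal L)$ for each center leaf
$\mathcal L$.

\begin{lemma}\label{lem:leafconj}
If $f$ is leaf conjugate to $A$, then it is center-fibered.
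\end{lemma}

\begin{proof}
Lift $\zeta$, and put $h'=(\pi^s+\pi^u)\zeta$. The continuous map $h'F-Ah'$
takes countably many values, so it is constant. By uniqueness of $h$, the maps
$h'$ and $h$ differ by a constant. So the fibers of $h$ are the center leaves.

Suppose $h(x)=h(y)$ for distinct points on one stable or unstable leaf. After
iterating, we may assume that they are arbitrarily close along this leaf. The
preimage under $\zeta$ of the segment from $\zeta(x)$ to $\zeta(y)$ is a center
path of small diameter. Hence $x$ and $y$ lie in one center plaque, which
contradicts transversality.
\end{proof}

For the rest of the paper, $f$ is center-fibered with $\ep$-weak center,
$\ep\le1/8$, and $A$ has no central factor. The letter $C$ denotes constants
which may depend on $f$ and $\ep$, but not on points or scales.

\begin{prop}\label{prop:flow}
For $v\in V^u$ and $x\in\bbR^n$ there is a unique point $\Phi_v(x)\in\Fu(x)$
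with $h(\Phi_v(x))=h(x)+v$. This defines a continuous action of $V^u$ which
commutes with $\bbZ^n$, permutes the center leaves, and satisfies
$F\Phi_v=\Phi_{Av}F$. There is $\delta\in(0,1)$ such that, for $L\ge1$ and
$|v|\le L$:
\begin{enumerate}
\item $d_u(F^{-k}x,F^{-k}\Phi_vx)\le CLe^{-\chi k}$ whenever
$Le^{-\chi k}\le\delta$;
\item $|\Phi_v(x)-x-v|\le CL^{2\ep}$;
\item if $d_c(y,y')\le\rho\le\delta$, then
$d_c(\Phi_vy,\Phi_vy')\le CL^{2\ep}\rho^{1-2\ep}$.
\end{enumerate}
The same holds for $v\in V^s$, with stable leaves and with time reversed
in {\rm(1)}.
\end{prop}

\begin{proof}
The map $h^u$ is injective on local unstable discs of a fixed small radius. By
compactness and invariance of domain, the image of the disc centered at $x$
contains a ball of uniform radius about $h^u(x)$. So if $\delta$ is small and
$k_0$ is the least integer with $Le^{-\chi k_0}\le\delta$, then
$h^u(F^{-k_0}x)+A^{-k_0}v$ has a preimage in the disc centered at $F^{-k_0}x$.
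The image of this point under $F^{k_0}$ is $\Phi_v(x)$. It is unique because $h$
is injective on $\Fu(x)$, and uniqueness gives continuity and the algebraic
properties. Since $e^{\chi k_0}\le CL$ and $F^{-1}$ contracts unstable leaves,
(1) follows.

The stable and unstable components in (2) are bounded, because
$h-\pi^s-\pi^u$ is bounded. Put $\Delta_k=\pi^c(F^{-k}\Phi_vx-F^{-k}x)$. As
$F-A$ is bounded, $\Delta_k=A\Delta_{k+1}+O(1)$. Also $\Delta_{k_0}=O(1)$.
Therefore $|\Delta_0|\le Ck_0e^{\ep\chi k_0}\le CL^{2\ep}$.

For (3), let $k$ be the least integer with $Le^{-\chi k}\le\rho$. By (1), the
map $\Phi_{A^{-k}v}$ moves points by at most $C\rho$. Join $F^{-k}y$ to
$F^{-k}y'$ by at most $Ce^{\ep\chi k}$ center arcs of length at most $\rho$. The
image of each arc under $\Phi_{A^{-k}v}$ is a center path of diameter at most
$C\rho$. If $\rho$ is small, it lies in one plaque, so its endpoints are at
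center distance at most $C\rho$. Applying $F^k$ gives
$d_c(\Phi_vy,\Phi_vy')\le Ce^{2\ep\chi k}\rho\le C(L/\rho)^{2\ep}\rho$.
\end{proof}

A \emph{move with $k$ legs of size $L$} is a composition of at most $k$ maps
$\Phi_v$ with $v\in V^s\cup V^u$ and $|v|\le L$. Its inverse is a move of the
same kind. Moves preserve accessibility classes. Dynamical coherence gives the
usual local product structure: if $|x-y|$ is small, there is a move $\gam$ with
two legs of size one such that
\begin{equation}\label{eq:lps}
\gam(x)\in\Fc(y)\quad\text{and}\quad d_c(\gam(x),y)\le C|x-y|.
\end{equation}

In the remainder of this section, $f$ is $C^{1+\al}$.

\begin{lemma}\label{lem:holder}
The bundle $E^c$ is uniformly $\al$-H\"older along center leaves.
\end{lemma}

\begin{proof}
Let $\omega(\rho)$ be the supremum of the distance between $E^{cs}(z)$ and
$E^{cs}(z')$ over pairs with $d_c(z,z')\le\rho$. On planes near $E^{cs}$,
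pulling back by $DF^N$ has Lipschitz constant at most $a=Ce^{-(1-\ep)\chi N}$.
The map $F^N$ expands center distances by at most $b=Ce^{\ep\chi N}$. Fix $N$
with $b>1$ and $ab<1/2$. Since $DF^N$ is $\al$-H\"older,
$\omega(\rho)\le a\,\omega(b\rho)+C_N\rho^\al$ for small $\rho$. Iterating this
inequality shows that $\omega(\rho)/\rho^\al$ is bounded. The same argument
applies to $E^{cu}$, and $E^c=E^{cs}\cap E^{cu}$.
\end{proof}

So center leaves have uniform $C^{1+\al}$ charts. For a $C^1$ map $g$ from a
center leaf to $\bbR^n$, regard $Dg(z)$ as an $n\times n$ matrix by precomposing
with the orthogonal projection onto $E^c(z)$. Let $\|g\|_\beta$ be the maximum
of $1$, $\sup\|Dg\|$, and the $\beta$-H\"older constant of $Dg$ for $d_c$. For
maps between center leaves, the chain rule gives
\begin{equation}\label{eq:chain}
\|g_1\circ\dots\circ g_k\|_\beta\le k\prod\nolimits_i\|g_i\|_\beta^2 .
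\end{equation}
We also use the standard interpolation inequality on a ball. If $0<\beta\le1$,
$\|\phi\|_{C^0}\le a\le1$ and $\|\phi\|_{C^{1+\beta}}\le b$ with $b\ge1$, then
\begin{equation}\label{eq:interp}
\|\phi\|_{C^{1+\beta/2}}\le Ca^{\beta/4}b .
\end{equation}

\begin{prop}\label{prop:smooth}
Let $\theta=\al/2$ and suppose $\ep<\al/64$. If $\gam$ is a move with $k$ legs
of size $L\ge1$, then on each center leaf $\gam$ is a $C^{1+\theta}$
diffeomorphism onto its image, and $\|\gam\|_\theta\le C_kL^{64k\ep}$.
\end{prop}

\begin{proof}
By \eqref{eq:chain}, it is enough to prove $\|\Phi_v\|_\theta\le CL^{32\ep}$ for
$|v|\le L$. By symmetry we take $v\in V^u$. Writing the difference of two
products of derivatives as a telescoping sum, and using Lemma \ref{lem:holder},
we get $\|F^{\pm j}\|_\al\le Ce^{2\ep\chi j}$ on center leaves.

Fix a smooth periodic plane field $N$ complementary to $E^c$. Let $j_0$ be the
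least integer for which $Le^{-\chi j_0}$ is below a small fixed constant. For
$j\ge j_0$, let $P_j(z)$ be the point where $z+N(z)$ meets the center plaque
through $\Phi_{A^{-j}v}(z)$. On a given center leaf, the implicit function
theorem and Proposition \ref{prop:flow}(1) give
\[
\|P_j\|_\al\le C,\qquad d_c\big(P_j(z),\Phi_{A^{-j}v}(z)\big)\le CLe^{-\chi j}.
\]
Put $g_j=F^jP_jF^{-j}$. Then $\|g_j\|_\al\le Ce^{8\ep\chi j}$, and for
$j\ge4j_0$,
\[
|g_j-\Phi_v|\le Ce^{\ep\chi j}Le^{-\chi j}\le Ce^{-\chi j/2}.
\]
By \eqref{eq:interp}, the $C^{1+\theta}$ norm of $g_{j+1}-g_j$ in each chart is
at most $Ce^{(8\ep-\al/8)\chi j}$. This is summable, so
$\|\Phi_v\|_\theta\le C\|g_{4j_0}\|_\al+C\le CL^{32\ep}$.
\end{proof}

\section{Density of accessibility classes on $\bbT^n$}\label{sec:dense}

In this section $f$ is only assumed to be $C^1$. Put
\[
\mu=2(n+2)(6n+2),\qquad\kappa=2\mu^n .
\]

\begin{prop}\label{prop:dense}
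Suppose $\ep\le1/(2\mu)$. For all sufficiently small $r$ and all
$x,y\in\bbR^n$, there are a move $\gam$ with $4n+2$ legs of size $r^{-\kappa}$
and $m\in\bbZ^n$ such that $\gam(x)+m\in\Fc(y)$ and $d_c(\gam(x)+m,y)\le r$.
\end{prop}

The idea is to translate a cycle by many multiples of a lattice vector close to
$V^s\oplus V^u$, and to bring the copies back along stable and unstable leaves.
They return to a region with too little homology for them to be independent. A
relation among them then produces a cycle of one dimension more.

We first describe the homology theory. Let $t_1,\dots,t_j\in\bbZ^n$ be linearly
independent, let $\Lam_j$ be the group they generate, and let $\tau_i$ be
translation by $t_i$. Let $p_1,\dots,p_j$ be non-zero real polynomials. For a
$\Lam_j$-invariant set $Y\subset\bbR^n$, let $C_*(Y)$ be the real singular chain
complex, and put
\[
C^{(j)}_*(Y)=C_*(Y)\Big/\sum_{i\le j}p_i(\tau_i)\,C_*(Y).
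\]
Its homology $H^{(j)}_*(Y)$ is the homology of $Y/\Lam_j$ with coefficients in
the local system $Q_j=\bbR[\Lam_j]/(p_1(\tau_1),\dots,p_j(\tau_j))$, which has
rank at most $\prod\deg p_i$. It is invariant under $\Lam_j$-equivariant
homotopies. If $Y/\Lam_j$ is a complex with $N$ cells, then
$\dim H^{(j)}_*(Y)\le N\dim Q_j$.

Suppose we add $t_{j+1}$ and $p_{j+1}$, and that $Y$ is $\Lam_{j+1}$-invariant.
The groups $C_*(Y)$ are free over $\bbR[\Lam_{j+1}]$, so the groups
$C^{(j)}_*(Y)$ are free over $Q_j\otimes\bbR[\tau_{j+1}^{\pm1}]$. Multiplication
by $p_{j+1}(\tau_{j+1})$ is therefore injective on them. We obtain an exact
sequence, natural in $Y$:
\begin{equation}\label{eq:exact}
H^{(j+1)}_{j+1}(Y)\xrightarrow{\ \partial\ }H^{(j)}_j(Y)
\xrightarrow{\ p_{j+1}(\tau_{j+1})\ }H^{(j)}_j(Y).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
We may assume that $y$ lies in the unit cube. Choose an integer $D_0$ between
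$r^{-2}/2$ and $r^{-2}$, and put $D_{j+1}=D_j^\mu$. Let
$U_0=B(y,1/D_0)+\bbZ^n$. Let $U_{j+1}$ be the union of the images of $U_j$ under
all moves with four legs of size $D_{j+1}$. These sets are $\bbZ^n$-invariant.

\begin{claim}\label{claim:cycle}
For $0\le j\le n$, there are $t_1,\dots,t_j$ and $p_1,\dots,p_j$ as above, with
$\prod\deg p_i\le D_j$, and a compact set $S_j\subset B(0,D_j)$ such that
\begin{enumerate}
\item the open $1/D_j$-neighborhood of $S_j$ is contained in $U_j$;
\item the map $H^{(j)}_j(S_j+\Lam_j)\to H^{(j)}_j(\bbR^n)$ is non-zero.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the claim]
For $j=0$, take $S_0=\{y\}$. Assume the claim for some $j<n$, and write
\[
D=D_j,\qquad R=D^{6n+2},\qquad L=R^{n+2}.
\]
Then $D_{j+1}=L^2$, and $L^{4\ep}\le D$ by the choice of $\ep$. Since $r$ is
small, $D$ is large compared with all constants. Lemma \ref{lem:lattice} gives
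$t\in\bbZ^n$, independent of $t_1,\dots,t_j$, such that $|t^c|\le1/R$ and
$|t^s|,|t^u|\le L/R$. Put $t_{j+1}=t$ and
\[
S'=\{\Phi_w\Phi_v(z):z\in S_j,\ v\in V^u,\ w\in V^s,\ |v|,|w|\le L\}.
\]

We check that the $D^{-5}$-neighborhood of $S'$ lies in $U_{j+1}$. Let $x'$ be
within $D^{-5}$ of $z'=\Phi_w\Phi_v(z)$. By \eqref{eq:lps}, two short legs take
$x'$ to a point at center distance at most $CD^{-5}$ from $z'$. Now apply
$\Phi_{-v}\Phi_{-w}$, and use Proposition \ref{prop:flow}(3) twice. The
resulting point is at distance at most
\[
CL^{4\ep}(D^{-5})^{1-4\ep}\le CD^{-3/2}<1/D
\]
from $z$, so it belongs to $U_j$. Hence $x'\in U_{j+1}$.

For integers $0\le m\le R$, define
\[
\Psi_m(z)=\Phi_{-mt^s}\Phi_{-mt^u}(z)+mt .
\]
By Proposition \ref{prop:flow}(2), $\Psi_m(z)=z+mt^c+O(L^{2\ep})$. Thus
$\Psi_m(S_j)$ is contained both in $B(0,2D)$ and in $S'+mt$. Take a
$\bbZ^n$-invariant cubical grid whose cubes have diameter comparable to, and at
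most, $D^{-5}/2$. Let $P$ be the union of the closed cubes which meet some
$\Psi_m(S_j)$. Then $P$ has at most $CD^{6n}$ cells, and so
\[
\dim H^{(j)}_j(P+\Lam_j)\le CD^{6n+1}\le R .
\]
Choose $\omega\in H^{(j)}_j(S_j+\Lam_j)$ with non-zero image in
$H^{(j)}_j(\bbR^n)$. The $R+1$ classes $(\Psi_m)_*\omega$ satisfy a non-trivial
relation $\sum a_m(\Psi_m)_*\omega=0$ in $H^{(j)}_j(P+\Lam_j)$. Define
\[
p_{j+1}(X)=\sum a_mX^m,\qquad S_{j+1}=S'\cup P,\qquad Y=S_{j+1}+\Lam_{j+1}.
\]
The bound on the degrees, the inclusion $S_{j+1}\subset B(0,L^2)$ and property
(1) follow from the estimates above.

The maps $z\mapsto\Phi_{-smt^s}\Phi_{-smt^u}(z)+mt$, for $s\in[0,1]$, form a
$\Lam_j$-equivariant homotopy of maps $S_j+\Lam_j\to Y$ from $\tau_{j+1}^m$ to
$\Psi_m$. Hence $p_{j+1}(\tau_{j+1})\omega=0$ in $H^{(j)}_j(Y)$. By
\eqref{eq:exact}, $\omega=\partial\omega'$ for some
$\omega'\in H^{(j+1)}_{j+1}(Y)$. By naturality, $\partial$ takes the image of
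$\omega'$ in $H^{(j+1)}_{j+1}(\bbR^n)$ to the image of $\omega$ in
$H^{(j)}_j(\bbR^n)$. The latter is non-zero, which proves (2).
\end{proof}

The quotient $\bbR^n/\Lam_n$ is a torus. The complement of a point in it is
homotopy equivalent to a complex of dimension $n-1$, so it has no homology in
degree $n$ with any local coefficients. Property (2) for $j=n$ thus forces
$S_n+\Lam_n=\bbR^n$, and so $U_n=\bbR^n$. It follows that a move with $4n$ legs
of size $D_n\le r^{-\kappa}$ takes $x$ into $B(y,2r^2)+\bbZ^n$. Two more legs,
given by \eqref{eq:lps}, finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Proposition \ref{prop:dense} shows that every class is dense. Transitivity
follows by Brin's argument \cite{Brin}. If every point is non-wandering, then
the points which are recurrent in both time directions are dense. An invariant
open set contains the stable and unstable leaves of each such point in it, so
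its closure is $us$-saturated. Hence every non-empty invariant open set is
dense.
\end{proof}

\section{Measurable saturated sets}\label{sec:meas}

We first prove a criterion which does not involve partial hyperbolicity.

\begin{prop}\label{prop:criterion}
For $d\ge1$ and $\theta\in(0,1]$ there is $\eta>0$ with the following property.
Let $u$ be a bounded measurable function on $B(0,2)\subset\bbR^d$. Suppose that,
for all sufficiently small $r$ and all $p,q\in B(0,1)$, there is a $C^1$
embedding $g:B(p,r^\eta)\to B(0,2)$ such that
\begin{enumerate}
\item $u\circ g=u$ and $|g(p)-q|\le r$;
\item $\|Dg\|$, $\|(Dg)^{-1}\|$ and the $\theta$-H\"older constant of $Dg$ are
at most $r^{-\eta}$.
\end{enumerate}
Then $u$ is almost everywhere constant on $B(0,1/2)$.
\end{prop}

The derivatives of the maps $g$ are unbounded, so density points cannot be used
directly. Instead we find one scale at which some of the maps are close to
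translations. We then show that $u$ is extremely flat at that scale, enough to
control the neighboring scales too.

\begin{proof}
Assume $|u|\le1$. Put $J=7d^2$, fix an integer $T\ge2(2J+d+4)/\theta$, and let
$\eta=1/(30T)$. For a large integer $w$, set
\[
r=w^{-3T},\qquad K=r^{-\eta}=w^{1/10},\qquad\tau=w^{-2J-d-3}.
\]
In this proof, constants do not depend on $w$.

\begin{claim}\label{claim:affine}
For $p,q\in B(0,1)$ there is a matrix $M=M(p,q)$ with $\|M^{\pm1}\|\le K$ such
that the affine map $a(x)=q+M(x-p)$ satisfies
\[
\Big|\int(u\circ a-u)\phi\,\Big|
\le\tau\ell^d\big(\|\phi\|_\infty+\ell\|\nabla\phi\|_\infty\big)
\]
for every $\ell\in[w^{-2T},w^{-T/2}]$ and every $C^1$ function $\phi$ supported
in $\overline{B(p,\ell)}$.
\end{claim}

\begin{proof}[Proof of the claim]
Take $g$ from the hypothesis, $M=Dg(p)$, and $k=a^{-1}\circ g$. On $B(p,2\ell)$
we have $\|Dk-I\|\le\tau'$ and $|k(x)-x|\le\tau'\ell$, where
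\[
\tau'=CK^2(\ell^\theta+r/\ell)\le Cw^{1/5-\theta T/2}=o(\tau).
\]
In particular, $k(B(p,2\ell))$ contains the support of $\phi$. As
$u\circ a\circ k=u$, a change of variables gives
\[
\int(u\circ a)\phi=\int_{B(p,2\ell)}u\,(\phi\circ k)\,|\det Dk| .
\]
The function $(\phi\circ k)|\det Dk|$ differs from $\phi$ by at most
$C\tau'(\|\phi\|_\infty+\ell\|\nabla\phi\|_\infty)$.
\end{proof}

Let $Q_0$ be the cube of side $w^{-T}$ centered at the origin. Divide it
repeatedly into $w^d$ equal subcubes, so that cubes of generation $j$ have side
$w^{-T-j}$. For $b\in Q_0$, write $M_b=M(0,b)$. Partition the matrices of norm
at most $K$ into at most $w^{6d^2}$ sets of diameter at most $w^{-5}$. This
partitions the points $b\in Q_0$ into classes.

\begin{claim}\label{claim:scale}
There are a class $S$ and a cube $Q$ of generation $j<J$ such that $S\cap Q$ has
width at least $w^{-T-j-1}$ in every direction.
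\end{claim}

\begin{proof}[Proof of the claim]
Otherwise each class meets at most $Cw^{d-1}$ of the $w^d$ children of any cube
of generation less than $J$. The classes together then meet at most
$w^{6d^2}(Cw^{d-1})^J<w^{dJ}$ cubes of generation $J$. But they cover $Q_0$.
\end{proof}

Fix $b_0\in S\cap Q$, and put $\ell=w^{2-T-j}$ and $v(y)=u(b_0+\ell y)$. For
$b\in S\cap Q$, define
\[
e_b=(b-b_0)/\ell,\qquad a_b(y)=e_b+M_bM_{b_0}^{-1}y .
\]
Then $|e_b|\le Cw^{-2}$ and $\|Da_b-I\|\le w^{-4}$. By Claim \ref{claim:scale},
for each unit vector $\xi$ there is $b\in S\cap Q$ with
$|\xi\cdot e_b|\ge w^{-3}/3$.

The substitution $y=M_{b_0}x/\ell$ turns $v(y)$ into $u(b_0+M_{b_0}x)$, and
$v(a_by)$ into $u(b+M_bx)$. Compare both with $u(x)$, using Claim
\ref{claim:affine} at scale $2K\ell$. For $\phi$ supported in $B(0,2)$, this
gives
\begin{equation}\label{eq:almost}
\Big|\int(v\circ a_b-v)\phi\,\Big|\le C\tau K^{2d+2}\|\phi\|_{C^1}
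\le\tau w^d\|\phi\|_{C^1}.
\end{equation}

For $i\ge1$, let $N_i$ be the supremum of $|\int v\nabla\phi|$ over smooth
functions $\phi$ compactly supported in $B(0,1+1/i)$ with $\|\phi\|_{C^i}\le1$.

\begin{claim}\label{claim:flat}
We have $N_{2J+1}\le Cw^{-2J}$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $i\le2J$, and let $\phi$ be a test function for $N_{i+1}$. For
$b\in S\cap Q$, put $Z=a_b-\id$ and $a^s=\id+sZ$. Differentiating in $s$ gives
\[
\int(v\circ a_b-v)\phi=-\int v\operatorname{div}\Theta,\qquad
\Theta=\int_0^1\frac{(\phi Z)\circ(a^s)^{-1}}{\det Da^s}\,ds .
\]
This is immediate for smooth $v$, and follows in general by approximation. The
field $\Theta$ is supported in $B(0,1+1/i)$. On this ball, $Z-e_b$ has $C^i$
norm $O(w^{-4})$. Also $|e_b|=O(w^{-2})$, and $a^s$ is $O(w^{-2})$-close to the
identity. Hence $\|\Theta-\phi e_b\|_{C^i}\le Cw^{-4}$. With \eqref{eq:almost},
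we get
\[
\Big|e_b\cdot\int v\nabla\phi\,\Big|\le Cw^{-4}N_i+\tau w^d .
\]
Choosing $b$ according to the direction of $\int v\nabla\phi$ shows that
\[
N_{i+1}\le Cw^{-1}N_i+3\tau w^{d+3}=Cw^{-1}N_i+3w^{-2J}.
\]
Since $N_1\le C$, the claim follows by induction.
\end{proof}

We now transport this estimate to every point. Let $\psi$ be a smooth mollifier
supported in the unit ball. Put $\rho=\ell/K$,
$\psi_\rho(x)=\rho^{-d}\psi(x/\rho)$ and $u_\rho=u*\psi_\rho$. Fix $p\in B(0,1)$
and a unit vector $\xi$, and let $\phi(x)=\psi_\rho(p-x)$. Apply Claim
\ref{claim:affine} at scale $\rho$, with $q=b_0$ and $M=M(p,b_0)$. It gives
\[
|\partial_\xi u_\rho(p)|=\Big|\int u\,\partial_\xi\phi\,\Big|
\le\Big|\int(u\circ a)\,\partial_\xi\phi\,\Big|+C\tau\rho^{-1}.
\]
The function $\hat\phi(y)=\phi(p+\ell M^{-1}y)$ is supported in the closed unit
ball, and $\|\hat\phi\|_{C^{2J+1}}\le C\rho^{-d}K^{4J+2}$. By Claim
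\ref{claim:flat},
\[
\Big|\int(u\circ a)\,\partial_\xi\phi\,\Big|
=\frac{\ell^{d-1}}{|\det M|}\Big|M\xi\cdot\int v\nabla\hat\phi\,\Big|
\le C\rho^{-1}K^{2d+4J+2}w^{-2J}.
\]
As $K=w^{1/10}$ and $J=7d^2$, we conclude that
\begin{equation}\label{eq:gradient}
|\nabla u_\rho|\le C\rho^{-1}w^{-J-1}\quad\text{on }B(0,1).
\end{equation}

Let $\rho$ and $\rho'$ be the scales obtained for $w$ and $2w$. Since
$0\le j<J$, both $\rho/\rho'$ and $\rho'/\rho$ are at most $Cw^{J-1}$. We have
$u_\rho*\psi_{\rho'}=u_{\rho'}*\psi_\rho$, so \eqref{eq:gradient} gives, on
$B(0,1/2)$,
\[
|u_\rho-u_{\rho'}|
\le|u_\rho-u_\rho*\psi_{\rho'}|+|u_{\rho'}*\psi_\rho-u_{\rho'}|\le Cw^{-2}.
\]
As $w$ runs through the powers of two, the functions $u_\rho$ therefore converge
uniformly on $B(0,1/2)$. So $u$ agrees almost everywhere on this ball with a
continuous function $\bar u$. For $p,q\in B(0,1/2)$ and $g$ as in the
hypothesis, $\bar u\circ g=\bar u$ holds almost everywhere near $p$, and hence
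at $p$. Letting $r\to0$ gives $\bar u(p)=\bar u(q)$.
\end{proof}

We return to $f$, which is now $C^{1+\al}$ with $\ep<\al/64$. The center
foliation need not be absolutely continuous. The following lemma is enough for
saturated sets.

\begin{lemma}\label{lem:slice}
Let $D$ be a small open center disc, and let
\[
\Sigma=\bigcup_{z\in D}\Fu_{\rm loc}(z),\qquad
N=\bigcup_{y\in\Sigma}\Fs_{\rm loc}(y).
\]
If $X$ is measurable and $us$-saturated, then $X\cap D$ is measurable in $D$,
and it is null in $D$ if and only if $X\cap N$ is null.
\end{lemma}

\begin{proof}
Let $\varpi:N\to D$ be the projection along these stable and unstable plaques.
The set $\Sigma$ is open in a center-unstable leaf. By Proposition
\ref{prop:smooth}, the unstable holonomies between its center plaques are
uniformly bi-Lipschitz. Let $B\subset D$ be a small ball of radius $\rho$
centered at $z$. Inside the center-unstable leaf, $\varpi^{-1}(B)\cap\Sigma$
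then lies in the $C\rho$-neighborhood of an unstable disc about $z$ of fixed
size, and it contains the $\rho/C$-neighborhood of a smaller such disc. So its
volume is comparable to that of $B$. It follows that $\varpi$ pushes the volume
of $\Sigma$ to a measure equivalent to the volume of $D$. The stable foliation
is absolutely continuous \cite{BP}. Hence a Borel set $Z\subset D$ is null if
and only if $\varpi^{-1}(Z)$ is null.

Choose $\sigma$-compact subsets of $X\cap N$ and $N\setminus X$ whose union has
full measure in $N$. Their projections are Borel subsets of $X\cap D$ and
$D\setminus X$. The rest of $D$ has null preimage, so it is null. Both
assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $d=\dim E^c$ and $\theta=\al/2$, and let $\eta$ be given by Proposition
\ref{prop:criterion}. Besides the earlier conditions, we require
$128(4n+2)\kappa\ep\le\eta/4$. As $d<n$, this holds for all $\ep$ below a bound
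depending only on $n$ and $\al$.

Let $X\subset\bbR^n$ be the lift of a measurable $us$-saturated set. Let
$\iota:B(0,2)\to\Fc(x_0)$ be a $C^{1+\al}$ chart for a small center disc about a
point $x_0$. The function $u=1_X\circ\iota$ is measurable by Lemma
\ref{lem:slice}.

Given $p,q\in B(0,1)$, apply Proposition \ref{prop:dense} to $\iota(p)$ and
$\iota(q)$, with $r^2$ in place of $r$. The resulting map $\tilde\gam=\gam+m$
preserves $X$ and the leaf $\Fc(x_0)$. By Proposition \ref{prop:smooth},
$\|\tilde\gam^{\pm1}\|_\theta\le Cr^{-\eta/4}$. For small $r$, the map
$g=\iota^{-1}\tilde\gam\iota$ is thus defined on $B(p,r^\eta)$ and satisfies the
hypotheses of Proposition \ref{prop:criterion}. So $u$ is almost everywhere
constant near the origin. By Lemma \ref{lem:slice}, either $X$ or its complement
is null in a neighborhood of $x_0$. Since $\bbR^n$ is connected, the same
alternative holds at every point.
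\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ergodic}]
By \cite[Theorem 0.1]{BW}, a $C^2$ volume-preserving partially hyperbolic
diffeomorphism which is center bunched and essentially accessible has the
Kolmogorov property. Since $2\ep<1$, a large iterate of $f$ is center bunched.
It has the same accessibility classes as $f$, so it has the Kolmogorov property,
and then so does $f$. The last assertion follows from the result of \cite{FPS}
stated in the introduction.
\end{proof}

\section{Rigidity of the center dynamics}\label{sec:rigid}

We keep $\theta=\al/2$ and the previous conditions on $\ep$, and we also assume
$128\ep<\theta/(32\kappa)$. Call a move a \emph{loop} if the vectors of its legs
add up to zero. A loop preserves $h$, and hence every center leaf. Multiplying
all the vectors by $s\in[0,1]$ joins it to the identity through loops.

\begin{prop}\label{prop:rigid}
If every loop is the identity, then $f$ is conjugate to $A$ by a homeomorphism
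which is a $C^{1+\theta/2}$ diffeomorphism along center leaves. If $A$ is
hyperbolic, then $f$ is Anosov.
\end{prop}

\begin{proof}
The actions of $V^s$ and $V^u$ commute, so they define an action $\Phi_b$ of
$V^s\oplus V^u$. For $R\ge1$, let $\xi_R(x)$ be the average of $\pi^c\Phi_b(x)$
over the ball $|b|\le R$. Then $\xi_R(x+m)=\xi_R(x)+m^c$ for $m\in\bbZ^n$.
Proposition \ref{prop:flow}(2) gives $|\pi^c(\Phi_bx-x)|\le CR^{2\ep}$ for
$|b|\le2R$. Comparing the averages over a ball and over a translate of it, we
obtain
\begin{equation}\label{eq:folner}
|\xi_R\circ\Phi_b-\xi_R|\le C|b|R^{2\ep-1}\le CR^{-1/4}
\qquad\text{for }|b|\le R^{1/2}.
\end{equation}
The function $\delta_R=\xi_{2R}-\xi_R$ is periodic. By Proposition
\ref{prop:smooth}, $\|\delta_R\|_\theta\le CR^{128\ep}$ on each center leaf.

Apply Proposition \ref{prop:dense} with $r=R^{-1/(4\kappa)}$. For large $R$, the
move it provides is some $\Phi_b$ with $|b|\le R^{1/2}$. So for all $x$ and $y$,
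\[
|\delta_R(x)-\delta_R(y)|\le CR^{-1/4}+CR^{128\ep-1/(4\kappa)}
\le CR^{-1/(8\kappa)}.
\]
By \eqref{eq:interp}, the $C^{1+\theta/2}$ norm of $\delta_R-\delta_R(0)$ in
each center chart is at most $CR^{128\ep-\theta/(32\kappa)}$. This is summable
over the powers of two. Along them, $\xi_R-\xi_R(0)$ therefore converges
uniformly to a continuous map $h^c:\bbR^n\to V^c$, which is uniformly
$C^{1+\theta/2}$ along center leaves. In particular, its center derivative is
continuous on $\bbR^n$. The map $h^c-\pi^c$ is periodic, and \eqref{eq:folner}
gives $h^c\circ\Phi_b=h^c$.

Put $\Psi=h+h^c$. Since $\Psi-\id$ is periodic, $\Psi$ is surjective. So $h^c$
maps each center leaf onto $V^c$, and by Sard's theorem its center derivative is
invertible somewhere. The set of points where this derivative is invertible is
open, periodic and $us$-saturated. By Theorem \ref{thm:dense}, it is all of
$\bbR^n$. The inverse of the derivative is then uniformly bounded. As center
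leaves are complete, $h^c$ restricts on each of them to a covering of $V^c$, and
hence to a diffeomorphism. Thus $\Psi$ is bijective and descends to a
homeomorphism of $\bbT^n$.

The function $h^cF-Ah^c$ is continuous, periodic and invariant under moves, so
it is constant. Hence $\Psi$ conjugates $f$ to an affine map with linear part
$A$. Since $A$ has no central factor, $1$ is not an eigenvalue, and a
translation conjugates this affine map to $A$. Finally, the center derivative of
$h^c$ is a continuous conjugacy between $Df|_{E^c}$ and $A|_{V^c}$. If $A$ is
hyperbolic, it splits $E^c$ into a uniformly contracted bundle and a uniformly
expanded bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Join a loop $\gam$ to the identity through loops $\gam_s$. The path
$s\mapsto\gam_s(x)$ lies in the center leaf and in the $us$-leaf of $x$. These
leaves are transverse, so their intersection is countable and the path is
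constant. Proposition \ref{prop:rigid} now applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dichotomy}]
The set of points fixed by all loops is closed and periodic. It is
$us$-saturated, because a conjugate of a loop by a move is a loop. By Theorem
\ref{thm:dense}, it is empty or equal to $\bbR^n$. In the second case,
Proposition \ref{prop:rigid} applies.

In the first case, we show that some class has interior in a center leaf. By
\eqref{eq:lps}, this class then has interior in $\bbR^n$. Its projection to
$\bbT^n$ meets every class, so $f$ is accessible. If $\dim E^c=1$, any
non-constant path $\gam_s(x)$ provides the required interior.

Suppose $\dim E^c=2$. We use an argument in the style of Yamabe \cite{Yamabe}.
Let $p$ be a lift of the periodic point, and let $G$ be the lift of an iterate
of $f$ which fixes $p$ and has non-real center eigenvalues there. Work in a
center chart with $p=0$, and let $B$ be the center derivative of $G$ at $p$.
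Take a path of loops from the identity to a loop which moves $p$. Restart it at
the end of the maximal initial time interval on which $p$ is fixed, composing
with the inverse of the loop at that time. This gives a path of loops $\gam_s$
with $\gam_0=\id$ and $\gam_s(p)\ne p$ for some arbitrarily small $s$. The maps
$\gam'_s=G\gam_sG^{-1}$ are also loops. By Proposition \ref{prop:smooth}, both
paths tend to the identity in $C^1$ near $p$ as $s\to0$.

For small $\rho$, let $\sigma$ be the first time at which
$|\gam_\sigma(p)|=\rho$, and put $e=\gam_\sigma(p)$. Then $\sigma\to0$ as
$\rho\to0$. Fix a large integer $N$. On any ball of radius $O(N\rho)$ about $p$,
and for $s\le\sigma$, the maps $\gam_s$ and $\gam_s'$ are within $o(\rho)$ of
the translations by $\gam_s(p)$ and $B\gam_s(p)$. For integers $i\ge0$ and
$s\in[0,1]$, put $\Gamma_{i+s}=\gam_{s\sigma}\gam_\sigma^i$, and define
$\Gamma'$ from $\gam'$ in the same way. If $\rho$ is small enough in terms of
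$N$, then
\[
\big|\Gamma_s\Gamma'_t(p)-(se+tBe)\big|\le C\rho
\qquad\text{for }(s,t)\in[0,N]^2,
\]
where $C$ is independent of $N$. Since $B$ has no real eigenvector, the angle
between the lines spanned by $e$ and $Be$ is bounded below. For $N$ large, a
degree argument shows that the image of $(s,t)\mapsto\Gamma_s\Gamma'_t(p)$ has
interior. This image lies in the accessibility class of $p$.
\end{proof}

\begin{thebibliography}{PSW97}

\bibitem[AU26]{AU}
F.~Argentieri and A.~Ulliana, \emph{Advances on stable ergodicity of toral
automorphisms}, arXiv:2603.23778.

\bibitem[BV00]{BV}
C.~Bonatti and M.~Viana, \emph{SRB measures for partially hyperbolic systems
whose central direction is mostly contracting}, Israel J. Math. 115 (2000).

\bibitem[Bri75]{Brin}
M.~Brin, \emph{Topological transitivity of one class of dynamic systems and
flows of frames on manifolds of negative curvature}, Funct. Anal. Appl. 9
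(1975).

\bibitem[BP74]{BP}
M.~Brin and Ya.~Pesin, \emph{Partially hyperbolic dynamical systems}, Izv.
Akad. Nauk SSSR Ser. Mat. 38 (1974).

\bibitem[Bro22]{Brown}
A.~Brown, \emph{Smoothness of stable holonomies inside center-stable
manifolds}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[BW10]{BW}
K.~Burns and A.~Wilkinson, \emph{On the ergodicity of partially hyperbolic
systems}, Ann. of Math. 171 (2010).

\bibitem[FP25]{FP}
S.~Fenley and R.~Potrie, \emph{Partially hyperbolic diffeomorphisms,
ergodicity, and transverse foliations in dimension 3}, arXiv:2510.15176.

\bibitem[FPS14]{FPS}
T.~Fisher, R.~Potrie and M.~Sambarino, \emph{Dynamical coherence of partially
hyperbolic diffeomorphisms of tori isotopic to Anosov}, Math. Z. 278 (2014).

\bibitem[Fra70]{Franks}
J.~Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. 14 (1970).

\bibitem[GS20]{GanShi}
S.~Gan and Y.~Shi, \emph{Rigidity of center Lyapunov exponents and
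$su$-integrability}, Comment. Math. Helv. 95 (2020).

\bibitem[GS23]{GoShi}
A.~Gogolev and Y.~Shi, \emph{Joint integrability and spectral rigidity for
Anosov diffeomorphisms}, Proc. Lond. Math. Soc. 127 (2023).

\bibitem[HS20]{HS}
A.~Hammerlindl and Y.~Shi, \emph{Accessibility of derived-from-Anosov systems},
arXiv:2003.07025.

\bibitem[HU14]{HU}
A.~Hammerlindl and R.~Ures, \emph{Ergodicity and partial hyperbolicity on the
3-torus}, Commun. Contemp. Math. 16 (2014).

\bibitem[HPS77]{HPS}
M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in
Math. 583, Springer, 1977.

\bibitem[Ma\~n78]{Mane}
R.~Ma\~n\'e, \emph{Contributions to the stability conjecture}, Topology 17
(1978).

\bibitem[Mil68]{Milnor}
J.~Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of
Manifolds, Prindle, Weber \& Schmidt, 1968.

\bibitem[Nak94]{Nakai}
I.~Nakai, \emph{Separatrices for non solvable dynamics on $\mathbb C,0$}, Ann.
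Inst. Fourier 44 (1994).

\bibitem[PSW97]{PSW}
C.~Pugh, M.~Shub and A.~Wilkinson, \emph{H\"older foliations}, Duke Math. J. 86
(1997).

\bibitem[RH05]{RH}
F.~Rodriguez Hertz, \emph{Stable ergodicity of certain linear automorphisms of
the torus}, Ann. of Math. 162 (2005).

\bibitem[Yam50]{Yamabe}
H.~Yamabe, \emph{On an arcwise connected subgroup of a Lie group}, Osaka Math.
J. 2 (1950).

\end{thebibliography}

\end{document}
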